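\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Convergence of renormalization for smooth maps]{Exponential convergence of renormalization for smooth unimodal maps of arbitrary combinatorial type}
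\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the renormalizations of two infinitely renormalizable $C^r$ unimodal maps, $r\ge 8$, with the same combinatorics and the same even critical order, approach each other exponentially fast in the $C^r$ norm. No bound on the periods is assumed. This was known for analytic maps, and for smooth maps of bounded type.

The difficulty in the smooth case is that the dilatation of an asymptotically holomorphic extension may add up to infinity along non-real orbits. We show that a small $C^8$ perturbation of a real polynomial-like map has an extension for which these sums are uniformly small. Such a perturbation is therefore conjugate to a holomorphic map by a nearly conformal homeomorphism, whatever its combinatorics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main results}

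The universality conjectures of Feigenbaum and Coullet--Tresser concern smooth maps, but their proofs go through holomorphic dynamics. For analytic maps, convergence of renormalization is known for every combinatorial type \cite{L3,AL}. The passage to smooth maps has been made only when the renormalization periods are bounded \cite{dMP,dFdMP}. In this paper we remove that restriction.

Fix an even integer $d\ge2$, and let $Q(z)=z^d$ and $I=[-1,1]$. A \emph{$C^r$ unimodal map of order $d$} is a map $f=\psi\circ Q\colon I\to I$, where $\psi$ is a decreasing $C^r$ diffeomorphism defined on a neighbourhood of $[0,1]$ and $\psi(1)=-1$. It is \emph{renormalizable} if there are $p\ge2$ and a symmetric interval $J$ such that $J,\dots,f^{p-1}(J)$ have disjoint interiors, $f^p(J)\subset J$ and $f^p(\partial J)\subset\partial J$. Take $p$ minimal and $J$ maximal. The \emph{renormalization} $\RR f$ is the unimodal map obtained from $f^p|_J$ by a linear change of coordinate. Two infinitely renormalizable maps have the \emph{same combinatorics} if their kneading sequences agree.

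\begin{thm}[Exponential convergence]\label{thm:main}
There is $\lambda\in(0,1)$, depending only on $d$, with the following property. Let $r\ge8$ be an integer, and let $f$ and $\tilde f$ be infinitely renormalizable $C^r$ unimodal maps of order $d$ with the same combinatorics. Then there is $C>0$ such that
\[
\|\RR^nf-\RR^n\tilde f\|_{C^r(I)}\le C\lambda^n\qquad\text{for all }n\ge0 .
\]
\end{thm}

We may take $\tilde f$ to be the polynomial with the combinatorics of $f$. So the renormalizations of $f$ are asymptotic to the full renormalization horseshoe of \cite{L3,AL}: passing from analytic to $C^8$ maps creates no new limiting behaviour.

\begin{rem}
A map of the form $f(c)-\phi^d$, where $\phi$ is a $C^r$ diffeomorphism vanishing at $c$, takes the form $\psi\circ Q$ in the coordinate $\phi$. Our normalization is thus only a convenience.
\end{rem}

\begin{rem}
To our knowledge the theorem is new even for $C^\infty$ maps with $d=2$. We do not expect the number $8$ to be optimal. Our method leaves the case $3\le r\le7$ open.
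\end{rem}

\subsection{Previous results}

\subsubsection{Analytic maps}
Sullivan \cite{Su} proved convergence of renormalization for bounded type, McMullen \cite{McM} showed that it is exponential, and Lyubich \cite{L2} proved hyperbolicity. Arbitrary combinatorics were treated by Lyubich \cite{L3} for $d=2$, and by Avila and Lyubich \cite{AL} for all even $d$. We use the last result.

\subsubsection{Smooth maps of bounded type}
Davie \cite{Da} treated period doubling in the class $C^{2+\varepsilon}$. De Melo and Pinto \cite{dMP} proved exponential convergence for $C^2$ maps of bounded type, and de Faria, de Melo and Pinto \cite{dFdMP} proved hyperbolicity in finite smoothness. Clark, de Faria and van Strien \cite{CdFvS} showed, also for bounded type, that asymptotically holomorphic extensions of deep renormalizations are topologically conjugate to polynomials. When the periods are bounded, one renormalization amplifies an error by a bounded factor. When they are not, an arbitrarily small error can change the next period.

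\subsubsection{Critical circle maps}
Here the smooth case is due to Guarino and de Melo \cite{GdM} for bounded type, and to Guarino, Martens and de Melo \cite{GMdM} for all rotation numbers. They approximate a deep renormalization by an analytic one, and then correct the rotation number by a monotone perturbation. Iterates of a folding map have no such monotonicity.

\subsubsection{Quasisymmetric rigidity}
Clark and van Strien \cite{CvS} proved that topologically conjugate $C^3$ maps are quasisymmetrically conjugate, under natural assumptions and for all combinatorics. Their theorem does not give constants close to $1$, and it does not address convergence of renormalization. They meet the same difficulty with smooth maps as we do in this paper; see Section~\ref{sec:ingredients}.

\subsection{Statement of the main theorems}

We write $K_F(z)\ge1$ for the dilatation of a quasiregular map $F$ at $z$. A set or a map is \emph{real-symmetric} if it respects complex conjugation. The first theorem contains no combinatorial hypothesis.

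\begin{thmx}[Straightening of smooth perturbations]\label{thm:A}
Let $V\subset\C$ be a bounded real-symmetric Jordan domain and let $L\subset V$ be compact. There are $\varepsilon_0,C>0$ such that the following holds. Let $U\subset L$ be open, and let $G\colon U\to V$ be a real-symmetric proper holomorphic map whose critical values are real. Let $\chi$ be a $C^8$ diffeomorphism of $\R$ which is the identity outside $V$, and suppose that $\varepsilon=\|\chi-\id\|_{C^8}\le\varepsilon_0$.

Then $\chi$ has a real-symmetric quasiconformal extension $\hat\chi\colon\C\to\C$, with $|\hat\chi-\id|\le C\varepsilon$, such that $F=\hat\chi\circ G$ satisfies
\begin{equation}\label{eq:sum}
\sum_{k\ge0,\ F^k(z)\in U}\log K_F(F^k(z))\le C\varepsilon\qquad\text{for almost every }z\in U .
\end{equation}
Moreover, there is a real-symmetric $e^{C\varepsilon}$-quasiconformal map $H\colon\C\to\C$ such that $H\circ F\circ H^{-1}$ is holomorphic on $H(U)$.
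\end{thmx}

The \emph{modulus} of a polynomial-like map $P\colon U\to V$ is that of the annulus $V\setminus\overline U$.

\begin{thmx}[Straightening of deep renormalizations]\label{thm:B}
There is $\lambda_0\in(0,1)$, depending only on $d$, such that for each infinitely renormalizable $C^8$ unimodal map $f$ of order $d$ there are $C,\mu>0$ with the following property. For all large $n$,
\[
\RR^nf=H_n^{-1}\circ P_n\circ H_n\quad\text{on }I .
\]
Here $P_n$ is a real-symmetric polynomial-like map of degree $d$ and modulus at least $\mu$, which restricts to a unimodal map of order $d$ on $I$. The map $H_n$ is an odd, real-symmetric, $(1+C\lambda_0^n)$-quasiconformal homeomorphism of $\C$ fixing $1$.
\end{thmx}

Since $H_n$ is a conjugacy, it controls all later renormalizations at once. This is why the size of the periods plays no role.

\section{Ingredients of the paper and a sketch of the proof}\label{sec:ingredients}

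\subsection{Old and new ingredients}

A $C^r$ interval map has an extension to the plane whose dilatation is $1+O(|\im z|^{r-1})$; see \cite{GSS} for the use of such extensions in dynamics. Clark and van Strien \cite{CvS} point out that the dilatation of the iterates can be summed along pullbacks that follow the real line, but not along all complex orbits. The non-real fixed points in a saddle-node cascade are their main example. In their argument only the real trace matters. They split the half-plane into a part where the dynamics has controlled dilatation and a part where it does not. On the second part they discard the dynamically defined map and use a geometric one, with the same effect on $\R$. The QC Criterion of \cite{KSS}, applied in the upper half-plane, then gives a quasisymmetric bound.

We also make a change off the real line, but to the extension of the map rather than to the conjugacy. We locate the points whose orbits collect too much dilatation, and move the $\dbar$-derivative of the extension away from them without changing its real trace. The cost is linear in the size of the perturbation, so the resulting constant is close to $1$.

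Several of our tools are borrowed. Bounding a Poincar\'e series by the area of disjoint preimages is classical \cite{Su83}. Lemma~\ref{lem:sampling} is a weighted form of Luecking's inequality for dominating sets \cite{Lu}. The use of $\dbar$-derivatives that are summable along orbits resembles the infinitesimal pullback argument of \cite{ALM}. The final step in Theorem~\ref{thm:A} is Sullivan's straightening of uniformly quasiregular maps \cite{Su83}.

\subsection{Sketch of the proof and organization of the paper}

Let $S(z)$ be the sum of $|\im z_k|^{17/4}$ along the orbit $z_k$ of $z$. The argument has three steps.
\begin{enumerate}
\item The postcritical set is real, so every inverse branch is univalent on the upper half of $V$. If these branches are nearly conformal, Koebe's theorem shows that $S$ is integrable.
\item If $S$ is integrable, the $\dbar$-derivative of the extension can be given an extra factor $(1+S)^{-5/4}$, at the cost of a few derivatives.
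\item With this factor, the dilatation along any orbit is bounded by a Riemann sum for $\int_0^\infty(1+x)^{-5/4}dx$. So the inverse branches are nearly conformal.
\end{enumerate}
Step (1) assumes what step (3) proves, and changing the extension changes $S$. We close this circle with a fixed point theorem.

Section~\ref{sec:tools} contains the analytic tools, Section~\ref{sec:straight} the proof of Theorem~\ref{thm:A}, and Section~\ref{sec:renorm} the proofs of Theorems~\ref{thm:B} and~\ref{thm:main}.

\section{Preliminary definitions and some tools}\label{sec:tools}

Let $\HH$ be the upper half-plane, and put
\[
\rho(z)=\frac{|\im z|}{1+|z|^2}.
\]
Hyperbolic metrics have curvature $-1$. We refer to \cite{LV} for standard facts on quasiconformal maps.

\subsection{Quasiconformal flows}

For $0<\delta\le1$, let $\BB_\delta$ be the set of measurable functions $\beta\colon[0,1]\times\C\to\C$ such that
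\[
\beta(t,\bar z)=\overline{\beta(t,z)},\qquad |\beta(t,z)|\le\delta\rho(z)^{9/2}.
\]
With the weak-$*$ topology on $\beta/\rho^{9/2}\in L^\infty$, this set is convex, compact and metrizable. Put
\[
v_\beta(t,z)=\frac1\pi\int_\C\frac{\beta(t,\zeta)}{z-\zeta}\,dA(\zeta),
\]
so that $\dbar v_\beta=\beta$. By symmetry,
\begin{equation}\label{eq:trace}
v_\beta(t,x)=\frac2\pi\re\int_\HH\frac{\beta(t,\zeta)}{x-\zeta}\,dA(\zeta)\qquad\text{for }x\in\R .
\end{equation}
The following is a form of Reimann's theorem \cite{Re}.

\begin{lem}\label{lem:flow}
The equation $\dot z=v_\beta(t,z)$ defines real-symmetric homeomorphisms $\varphi_t$ of $\C$, with $\varphi_0=\id$ and $|\varphi_t-\id|\le C\delta$. Moreover:
\begin{enumerate}
\item the maps $\varphi_t^{\pm1}$ depend continuously on $\beta$, locally uniformly in $(t,z)$;
\item if $k$ is bounded and continuous, and $|\beta(t,z)|\le k(\varphi_t^{-1}(z))$ almost everywhere, then each $\varphi_t$ is quasiconformal and $\log K_{\varphi_t}\le2k$ almost everywhere.
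\end{enumerate}
In particular, $\varphi_t$ is $e^{2\delta}$-quasiconformal.
\end{lem}

\begin{proof}
The fields $v_\beta$ are bounded by $C\delta$ and have modulus of continuity $Cs\log(e+1/s)$ in $z$. By Osgood's theorem the flows exist and are unique, and they and their inverses are equicontinuous. If $\beta_n\to\beta$, then $\int_a^bv_{\beta_n}(t,z)\,dt\to\int_a^bv_\beta(t,z)\,dt$ for all $a,b,z$. By the common modulus of continuity, every limit of trajectories is a trajectory of $v_\beta$. Uniqueness gives (1).

For (2), mollify $v_\beta$ in $z$. The flow $\varphi'_t$ of a field $v'$ that is smooth in $z$ satisfies
\[
\log K_{\varphi'_t}(z)\le2\int_0^t|\dbar v'|(u,\varphi'_u(z))\,du .
\]
The mollified flows converge to $\varphi_t$ locally uniformly, so the right side is at most $2k(z)+o(1)$, locally uniformly. Now use the lower semicontinuity of the maximal dilatation on small discs.
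\end{proof}

\subsection{An area estimate}

\begin{lem}\label{lem:area}
Let $\Omega\ne\C$ be a simply connected plane domain, and let $B(R)$ be the hyperbolic disc of radius $R$ about a point $z_0\in\Omega$. Let $1\le K\le2$ and $a>0$. Every $K$-quasiconformal embedding $g\colon\Omega\to\C$ satisfies
\[
\area g(B(R))\le C(a)\,e^{4KR}\area g(B(a))\qquad\text{for all }R>0 .
\]
\end{lem}

\begin{proof}
Write $g=h\circ\omega$, where $\omega$ maps $\Omega$ $K$-quasiconformally onto the unit disc, $\omega(z_0)=0$, and $h$ is conformal. By the quasiconformal Schwarz lemma, $\omega(B(R))$ lies within hyperbolic distance $KR+C$ of $0$, and $\omega(B(a))$ contains a disc about $0$ whose radius depends only on $a$. Koebe's growth theorem shows that $g(B(R))$ has diameter at most $C|h'(0)|e^{2KR}$. The one-quarter theorem shows that $g(B(a))$ contains a disc of radius $c(a)|h'(0)|$.
\end{proof}

\subsection{A sampling inequality}

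\begin{lem}\label{lem:sampling}
For each $A>0$ there is $C(A)$ such that the following holds. Let $S\ge0$ be measurable on $\HH$ with $\int_\HH S\le A$. If $q$ is holomorphic on $\HH$ and $\int_\HH|q|\rho^7<\infty$, then
\[
\int_\HH|q|\,\rho^7\le C(A)\int_\HH|q|\,\rho^{9/2}(1+S)^{-5/4}.
\]
\end{lem}

\begin{proof}
Let $0<\eta\le1/8$. For $z\in\HH$ with $y=\im z$, let $D_z$ and $D'_z$ be the discs about $z$ of radii $\eta y$ and $y/2$. On $D'_z$ the function $\rho$ is comparable to $\rho(z)$, with absolute constants. Cauchy's estimate gives
\[
|q(z)|\le|q(\zeta)|+C_0\eta\avg_{D'_z}|q|\qquad(\zeta\in D_z),
\]
with $C_0$ absolute. On at least half of the area of $D_z$ we have $S\le2A/(\pi\eta^2y^2)$, and hence $1+S\le C(A,\eta)\rho(z)^{-2}$. Averaging over this half, and using $7=9/2+5/2$, we get
\[
|q(z)|\rho(z)^7\le C'(A,\eta)\avg_{D_z}\big(|q|\rho^{9/2}(1+S)^{-5/4}\big)+C_1\eta\avg_{D'_z}\big(|q|\rho^7\big),
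\]
with $C_1$ absolute. By Fubini's theorem, the integral over $z\in\HH$ of either average of a function $u\ge0$ is at most $9\int_\HH u$. Choose $\eta$ with $9C_1\eta\le1/2$, integrate over $z$, and absorb the last term into the left side.
\end{proof}

\section{Straightening smooth perturbations}\label{sec:straight}

In this section we prove Theorem~\ref{thm:A}. All constants depend only on $V$ and $L$.

Choose a compact neighbourhood $L'\subset V$ of $L$. Choose a real-symmetric continuous function $\theta\colon\C\to[0,1]$, compactly supported in $V$ and equal to $1$ on $L'$. Put
\[
m=\theta\rho^{17/4},\qquad\Omega=V\cap\HH .
\]
The domain $\Omega$ is simply connected. Fix a hyperbolic disc $B_0$ of $\Omega$, with centre $z_0$, which is disjoint from $L'$. A real-symmetric Riemann map of $V$ takes $\Omega$ to a half-disc and is bi-Lipschitz on $\supp\theta$. Therefore
\begin{equation}\label{eq:dist}
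\operatorname{dist}_\Omega(z,z_0)\le\log\frac1{\im z}+C\qquad\text{for }z\in\Omega\cap\supp\theta .
\end{equation}

\subsection{The total error along an orbit}

Let $\beta\in\BB_\delta$ have flow $\varphi_t$. Define
\[
\Gamma=G\circ\varphi_1\colon D\to V,\qquad D=\varphi_1^{-1}(U).
\]
We take $\delta$ so small that $D\subset L'$. For $N\ge0$ put
\[
S_{\beta,N}=\sum_{k=0}^Nm\circ\Gamma^k,\qquad
w_{\beta,N}(t,z)=\delta\,\rho(z)^{9/2}\big(1+S_{\beta,N}(\varphi_t^{-1}(z))\big)^{-5/4},
\]
where a term $m\circ\Gamma^k$ is read as $0$ wherever it is undefined.

Suppose that $u$ is continuous with compact support in $V$. Since $G$ is proper, $u\circ G$, extended by zero, is continuous with compact support in $U$. By induction and Lemma~\ref{lem:flow}(1), the function $S_{\beta,N}$ is continuous, and it depends continuously on $\beta$ in the uniform norm. Thus
\begin{equation}\label{eq:cont}
\beta_n\to\beta\quad\Longrightarrow\quad w_{\beta_n,N}\to w_{\beta,N}\ \text{ pointwise}.
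\end{equation}
Note also that $w_{\beta,N}$ is positive off the real line, is invariant under conjugation, and decreases with $N$.

\begin{prop}\label{prop:self}
There are $\delta_0,C_1,A>0$, independent of $N$, with the following property. Suppose that $\delta\le\delta_0$, $\beta\in\BB_\delta$ and $|\beta|\le w_{\beta,N}$. Then:
\begin{enumerate}
\item for almost every $z\in D$,
\[
\sum_{j\le N,\ \Gamma^j(z)\in D}\log K_{\varphi_1}(\Gamma^j(z))\le C_1\delta ;
\]
\item $\int_\C S_{\beta,N}\circ\varphi_t^{-1}\le A$ for every $t\in[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $S=S_{\beta,N}$ and $K=1.01$. For small $\delta_0$, the maps $\varphi_t$ are $K$-quasiconformal and move points by at most $1$. So they are uniformly H\"older with exponent $1/K$ on bounded sets. They preserve $\R$, and therefore $\rho(\varphi_t(z))\le C\rho(z)^{1/K}$ on $V$. Apply Lemma~\ref{lem:flow}(2) with
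\[
k(z)=\delta(1+S(z))^{-5/4}\max_t\rho(\varphi_t(z))^{9/2}.
\]
Since $9/(2K)>17/4$ and $\theta=1$ on $D$, we obtain
\begin{equation}\label{eq:pointwise}
\log K_{\varphi_1}\le C\delta\,m\,(1+S)^{-5/4}\qquad\text{almost everywhere on }D .
\end{equation}
Let $z_j=\Gamma^j(z)\in D$ for $0\le j\le n$, where $n\le N$. Put $s_j=m(z_j)+\dots+m(z_n)$ and $s_{n+1}=0$. Then $S(z_j)\ge s_j$, so
\[
\sum_{j=0}^nm(z_j)(1+S(z_j))^{-5/4}\le\sum_{j=0}^n\frac{s_j-s_{j+1}}{(1+s_j)^{5/4}}\le\int_0^\infty\frac{dx}{(1+x)^{5/4}}=4 .
\]
Preimages of null sets under $\Gamma$ are null, so \eqref{eq:pointwise} gives (1).

We now prove (2). The map $\Gamma^k\colon\Gamma^{-k}(V)\to V$ is a proper branched covering. Its branch values are real, because the critical values of $G$ are real and $\Gamma$ is real-symmetric. So all its inverse branches are defined on $\Omega$. Let $\mathcal G$ be the collection of maps $\varphi_t\circ\Gamma^{-k}\colon\Omega\to\C$, where $0\le k\le N$ and $\Gamma^{-k}$ runs over these branches. By (1), each $g\in\mathcal G$ is a $K$-quasiconformal embedding if $\delta_0$ is small.

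The sets $g(B_0)$, $g\in\mathcal G$, are pairwise disjoint. For equal $k$ this holds because the branches are distinct. For unequal $k$ it holds because $\Gamma$ is undefined on $B_0$. All these sets lie in $\varphi_t(V)$, so
\begin{equation}\label{eq:disjoint}
\sum_{g\in\mathcal G}\area g(B_0)\le C .
\end{equation}
For $l\ge0$ let $\Omega_l=\{z\in\Omega\cap\supp\theta:\im z\ge2^{-l}\}$. On $\Omega$ we have $m\le C\sum_l2^{-17l/4}\,\mathbf 1_{\Omega_l}$. By \eqref{eq:dist} and Lemma~\ref{lem:area},
\[
\area g(\Omega_l)\le C\,2^{4Kl}\area g(B_0).
\]
The lower half of $V$ contributes as much as the upper half, and $m=0$ on $\R$. Hence
\[
\int_\C S\circ\varphi_t^{-1}=2\sum_{g\in\mathcal G}\int_{g(\Omega)}m\circ g^{-1}
\le C\sum_{l\ge0}2^{(4K-17/4)l}\sum_{g\in\mathcal G}\area g(B_0).
\]
Since $4K<17/4$, (2) follows from \eqref{eq:disjoint}.
\end{proof}

\subsection{Choosing the extension}

We may assume $\varepsilon>0$. On the real line put
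\[
\chi_t=\id+t(\chi-\id),\qquad u_t=(\chi-\id)\circ\chi_t^{-1}.
\]
Then $\chi_t$ is the flow of $u_t$, the field $u_t$ vanishes outside $V$, and $\|u_t\|_{C^8}\le C\varepsilon$. Fix a smooth even function $\xi$ with compact support, equal to $1$ near $0$, and set
\[
\hat u_t(x+iy)=\xi(y)\sum_{k=0}^7u_t^{(k)}(x)\frac{(iy)^k}{k!},\qquad\beta^0(t,\cdot)=\dbar\hat u_t .
\]
Where $\xi$ is locally equal to $1$, we have $\beta^0=u_t^{(8)}(x)(iy)^7/(2\cdot7!)$. It follows that
\begin{equation}\label{eq:beta0}
|\beta^0|\le C_2\,\varepsilon\rho^7 .
\end{equation}
The function $\hat u_t$ is $C^1$ with compact support, so it is the Cauchy transform of $\beta^0(t,\cdot)$. In particular, formula \eqref{eq:trace} with $\beta^0$ in place of $\beta$ gives $u_t(x)$.

We now fix
\[
\delta=C_2\,C(A)\,\varepsilon,
\]
where $A$ comes from Proposition~\ref{prop:self} and $C(A)$ from Lemma~\ref{lem:sampling}. We choose $\varepsilon_0$ so that $\delta\le\delta_0$.

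For $b\in\BB_\delta$, measure the error in the real trace by
\[
\mathcal E(b)=\sup_{t\in[0,1],\,x\in\R}\Big|\int_0^t\big(v_b(s,x)-u_s(x)\big)\,ds\Big| .
\]
This functional is convex. It is continuous on $\BB_\delta$, because the kernels $\mathbf 1_{[0,t]}(s)\rho(\zeta)^{9/2}/(x-\zeta)$ form a relatively compact subset of $L^1$. If $\mathcal E(b)=0$, then for almost every $t$ the field $v_b(t,\cdot)$ equals $u_t$ on $\R$. In that case the flow of $b$ extends $\chi_t$.

\begin{prop}\label{prop:fixed}
There is $\beta\in\BB_\delta$ such that $\mathcal E(\beta)=0$ and $|\beta|\le w_{\beta,N}$ for every $N$.
\end{prop}

\begin{proof}
In the first two steps $N$ is fixed.

\medskip\noindent\emph{Step 1: A fixed point.}
For $\beta\in\BB_\delta$, let
\[
\mathcal A(\beta)=\{b\in\BB_\delta:|b|\le w_{\beta,N}\},
\]
and let $\Phi(\beta)$ be the set of minimizers of $\mathcal E$ on $\mathcal A(\beta)$. It is non-empty, convex and compact.

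We claim that $\Phi$ has closed graph. Suppose that $\beta_n\to\beta$, $b_n\in\Phi(\beta_n)$ and $b_n\to b$. By \eqref{eq:cont} and dominated convergence, $b\in\mathcal A(\beta)$. Given $b'\in\mathcal A(\beta)$, the functions $b'_n=b'\,w_{\beta_n,N}/w_{\beta,N}$ belong to $\mathcal A(\beta_n)$ and converge to $b'$. Thus
\[
\mathcal E(b)=\lim\mathcal E(b_n)\le\lim\mathcal E(b'_n)=\mathcal E(b'),
\]
which proves the claim. By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, there is $\beta\in\Phi(\beta)$.

\medskip\noindent\emph{Step 2: The fixed point has the correct real trace.}
Write $w=w_{\beta,N}$. Since $|\beta|\le w$, Proposition~\ref{prop:self}(2) applies. Consider the real vector space of finite sums
\[
q(t,z)=\sum_j\frac{a_j(t)}{x_j-z},\qquad(t,z)\in[0,1]\times\HH,
\]
where $x_j\in\R$ and the $a_j$ are real, bounded and measurable. For each $t$, apply Lemma~\ref{lem:sampling} with $S=S_{\beta,N}\circ\varphi_t^{-1}$. By \eqref{eq:beta0} and the choice of $\delta$,
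\[
\Big|\re\int_0^1\!\!\int_\HH\beta^0q\Big|\le C_2\varepsilon\int_0^1\!\!\int_\HH|q|\rho^7\le\int_0^1\!\!\int_\HH|q|\,w .
\]
By the Hahn--Banach theorem in $L^1(w\,dt\,dA)$, there is a function $b$ on $[0,1]\times\HH$ with $|b|\le w$ such that
\[
\re\int_0^1\!\!\int_\HH bq=\re\int_0^1\!\!\int_\HH\beta^0q\qquad\text{for all such }q .
\]
Extend $b$ to the lower half-plane by symmetry. Then $b\in\mathcal A(\beta)$. Taking $q(s,z)=\mathbf 1_{[0,t]}(s)/(x-z)$ and using \eqref{eq:trace}, we find $\mathcal E(b)=0$. Since $\beta$ minimizes $\mathcal E$ on $\mathcal A(\beta)$, also $\mathcal E(\beta)=0$.

\medskip\noindent\emph{Step 3: Letting $N$ tend to infinity.}
Call the function just obtained $\beta_N$, and let $\beta$ be a limit of a subsequence. Then $\mathcal E(\beta)=0$. For $N\ge n$ we have $|\beta_N|\le w_{\beta_N,N}\le w_{\beta_N,n}$. By \eqref{eq:cont}, $|\beta|\le w_{\beta,n}$ for every $n$.
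\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{subsec:proofA}

Take $\beta$ from Proposition~\ref{prop:fixed} and let $\hat\chi=\varphi_1$. This map extends $\chi$, and $|\hat\chi-\id|\le C\varepsilon$.

Let $z_k\in U$ be an orbit of $F=\hat\chi\circ G$. The points $G(z_k)$ form an orbit of $\Gamma$, and $K_F(z_k)=K_{\varphi_1}(G(z_k))$. The point $G(z_k)$ lies in $D$ unless $z_{k+1}\notin U$. Proposition~\ref{prop:self}(1) holds for every $N$, so the sum in \eqref{eq:sum} is at most $C_1\delta+2\delta$. This proves \eqref{eq:sum}.

Let $\sigma_0$ be the standard conformal structure on $\C$. Define $\sigma_{n+1}=F^*\sigma_n$ on $U$, and $\sigma_{n+1}=\sigma_0$ off $U$. The conformal structures at a point form a hyperbolic plane, and pullback by a derivative is an isometry. So the distance between $\sigma_{n+1}(z)$ and $\sigma_n(z)$ equals $\log K_F(F^n(z))$ if $z,\dots,F^n(z)\in U$, and is zero otherwise.

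By \eqref{eq:sum}, the structures $\sigma_n$ converge almost everywhere to a structure $\sigma$ of dilatation at most $e^{C\varepsilon}$. It is real-symmetric and satisfies $F^*\sigma=\sigma$ on $U$. Let $H$ be the quasiconformal map which takes $\sigma$ to $\sigma_0$ and fixes $0$ and $1$. Then $H\circ F\circ H^{-1}$ is holomorphic. \qed

\begin{rem}\label{rem:sym}
If $U$ and $G$ are invariant under rotation by the $d$-th roots of unity, then so is $\sigma$. In that case $H$ commutes with these rotations.
\end{rem}

\section{Convergence of renormalization}\label{sec:renorm}

\subsection{A priori bounds and the analytic case}

We use three known results. Let $f$ be an infinitely renormalizable $C^3$ unimodal map of order $d$. Let $J_n$ and $p_n$ be the interval and the period that define $\RR^nf$.

\begin{thm}[Real bounds; \cite{Su}, {\cite[Section VI.2]{dMvS}}, \cite{vSV}]\label{thm:real}
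There are $\tau>0$ and $\lambda_0\in(0,1)$, depending only on $d$, and $C=C(f)$, such that the following holds for all large $n$, with $p=p_n$. There are open intervals $T_i\ni f^i(0)$, $1\le i\le p$, with $\overline{T_p}=(1+\tau)J_n$, such that:
\begin{enumerate}
\item $f$ maps $T_i$ diffeomorphically onto $T_{i+1}$ for $i<p$;
\item each map $f^{p-i}\colon T_i\to T_p$ has distortion at most $C$;
\item $\sum_i|T_i|^2\le C\lambda_0^n$.
\end{enumerate}
\end{thm}

Here (3) holds because the $T_i$ are comparable to the intervals of the $n$-th cycle, which have disjoint interiors and exponentially small lengths.

\begin{thm}[Complex bounds; \cite{LvS,LY,CvST}]\label{thm:complex}
Every accumulation point of $(\RR^nf)$ in $C^0(I)$ is the restriction of a real-symmetric polynomial-like map of degree $d$, whose filled Julia set is connected and meets $\R$ in $I$.
\end{thm}

For $C^3$ maps, \cite{CvST} gives quasiregular polynomial-like extensions of $\RR^nf$ with bounded geometry, definite modulus and dilatation tending to $1$. Theorem~\ref{thm:complex} is the limiting form of that statement.

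\begin{thm}[Avila--Lyubich \cite{AL}]\label{thm:AL}
There is $\lambda_1\in(0,1)$, depending only on $d$, such that the following holds. Let $P$ and $\tilde P$ be real-symmetric polynomial-like maps of degree $d$ and modulus at least $\mu$. Suppose that they restrict to infinitely renormalizable unimodal maps of order $d$ on $I$, with the same combinatorics. Then
\[
\|\RR^mP-\RR^m\tilde P\|_{C^0(I)}\le C(\mu)\lambda_1^m\qquad\text{for all }m\ge0 .
\]
\end{thm}

This is exponential contraction along hybrid classes. The two maps are hybrid equivalent by the rigidity theorems of \cite{L1,GS,KSS}.

\subsection{Splitting off the non-analytic part}

The next proposition is a quantitative form of convergence to the Epstein class; compare \cite{Su,dMP}. We include the proof because we need it in $C^r$ and for all combinatorics.

\begin{prop}\label{prop:split}
Let $f$ be infinitely renormalizable and $C^r$, $r\ge3$. There are finitely many pairs $(V,L)$ as in Theorem~\ref{thm:A}, and $C>0$, such that for all large $n$,
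\[
\RR^nf=\chi_n\circ G_n\quad\text{on }I ,
\]
where, for one of these pairs:
\begin{enumerate}
\item $G_n\colon U_n\to V$ is real-symmetric and polynomial-like of degree $d$, with $I\subset U_n\subset L$, and it is a univalent function of $z^d$;
\item $\chi_n$ is a diffeomorphism of $\R$, equal to the identity outside $V$, and $\|\chi_n-\id\|_{C^r}\le C\lambda_0^n$.
\end{enumerate}
The maps $G_n$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $I$.
\end{prop}

\begin{proof}
\emph{Step 1: Replacing the smooth pieces by M\"obius maps.}
Let $T=(-1-\tau,1+\tau)$ and $\C_T=\C\setminus(\R\setminus T)$. Identify $T_p$ with $T$ by the linear map that defines $\RR^nf$. Let $B_i\colon T\to T_i$ be the inverse of $f^{p-i}|_{T_i}$. Then $B_{i-1}$ is obtained from $B_i$ by applying $\psi^{-1}$ and then a real $d$-th root.

Let $M_i$ be the M\"obius map that agrees with $\psi^{-1}$ at the endpoints and the midpoint of $T_i$. Write $\psi^{-1}=M_i\circ e_i$ on $T_i$. After rescaling $T_i$ to unit length, $e_i$ fixes the endpoints and the midpoint, and its Schwarzian derivative is $O(|T_i|^2)$ in $C^{r-3}$. So in this coordinate
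\begin{equation}\label{eq:ei}
\|e_i-\id\|_{C^r}\le C|T_i|^2 .
\end{equation}
Define $E_i\colon T\to T_i$ in the same way as $B_i$, with each $\psi^{-1}$ replaced by the corresponding $M_j$. As a composition of real M\"obius maps and roots, $E_i$ extends univalently to $\C_T$. Write $B_i=E_i\circ\kappa_i$. Then $\kappa_p=\id$ and
\begin{equation}\label{eq:kappa}
\kappa_{i-1}=(E_i^{-1}\circ e_i\circ E_i)\circ\kappa_i .
\end{equation}
For $i=1$ we take \eqref{eq:kappa} as the definition of $\kappa_0$, so that $\psi^{-1}\circ B_1=M_1\circ E_1\circ\kappa_0$.

Let $T'=(1+\tau/3)I$ and $T''=(1+2\tau/3)I$. Suppose that $\|\kappa_i-\id\|_{C^r(T')}$ is smaller than a suitable constant depending only on $\tau$. Then $\kappa_i(T')\subset T''$, and
\[
|E_i(\kappa_i(I))|=|B_i(I)|\asymp|T_i|
\]
by Theorem~\ref{thm:real}(2). By Koebe's theorem, after rescaling $T_i$, the map $E_i$ and its inverse have bounded $C^{r+1}$ norms on definite neighbourhoods of $T''$ and $E_i(T'')$. So \eqref{eq:ei} and \eqref{eq:kappa} give
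\[
\|\kappa_{i-1}-\id\|_{C^r(T')}\le\|\kappa_i-\id\|_{C^r(T')}+C|T_i|^2 .
\]
By Theorem~\ref{thm:real}(3), for large $n$ this induction continues down to $i=1$, and
\[
\|\kappa_0-\id\|_{C^r(T')}\le C\lambda_0^n .
\]

Let $E^{(n)}$ be $M_1\circ E_1$, with its range rescaled by the $d$-th power of the scaling of $J_n$. Put $G_n=(E^{(n)})^{-1}\circ Q$. Then $\RR^nf=\kappa_0^{-1}\circ G_n$ on $I$. The map $E^{(n)}$ sends $\kappa_0(-1)$ to $1$ and $\kappa_0(\RR^nf(0))$ to $0$. Moreover $0<\RR^nf(0)\le1$, since $\RR^nf$ is infinitely renormalizable. Hence the $E^{(n)}$ form a precompact family of univalent maps on $\C_T$. This proves the last assertion of the proposition.

\medskip\noindent\emph{Step 2: The domains.}
Let $E$ be an accumulation point of $(E^{(n)})$. Then $G=E^{-1}\circ Q$ is an accumulation point of $(\RR^nf)$, so it has a polynomial-like extension as in Theorem~\ref{thm:complex}. The preimages of its range shrink to the filled Julia set, which meets $\R$ in $I$. We may therefore take the range $V$ to be a real-symmetric Jordan domain with $\overline V\subset\C_T$.

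By analytic continuation, $E\circ G=Q$ on the domain of $G$. Counting degrees, this domain is $Q^{-1}(E(V))$. It contains $I$ and is compactly contained in $V$. Thus there is a compact set $L\subset V$ such that
\[
I\subset U_n:=Q^{-1}(E^{(n)}(V))\subset L
\]
whenever $E^{(n)}$ is close to $E$. The set of accumulation points is compact, so finitely many pairs $(V,L)$ serve for all large $n$.

Finally, multiply $\kappa_0^{-1}-\id$ by a cut-off function which is supported in the interior of $V\cap T'$, equals $1$ near $I$, and depends only on $V$. Adding the identity gives $\chi_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Apply Theorem~\ref{thm:A} to the maps $G_n$ and $\chi_n$ of Proposition~\ref{prop:split}, with $\varepsilon\le C\lambda_0^n$. The constants are uniform, since only finitely many pairs $(V,L)$ occur. Let $H_n$ be the resulting conjugacy, normalized to fix $0$ and $1$, and let
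\[
P_n=H_n\circ\hat\chi_n\circ G_n\circ H_n^{-1}\colon\ H_n(U_n)\to H_n(\hat\chi_n(V)).
\]
We have $U_n\subset L$, and $\hat\chi_n$ is close to the identity. So for large $n$ the map $P_n$ is polynomial-like of degree $d$, with modulus bounded below. By Remark~\ref{rem:sym}, $H_n$ is odd and $P_n$ is a function of $z^d$. In particular $H_n(I)=I$. On $I$ we have $\hat\chi_n\circ G_n=\RR^nf$, which completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Take $H_n$ and $P_n$ from Theorem~\ref{thm:B}, and mark the corresponding objects for $\tilde f$ with a tilde. The odd homeomorphism $H_n$ takes the periodic intervals of $\RR^nf$ to those of $P_n$. Hence, for every $m\ge0$,
\[
\RR^mP_n=H_{n,m}\circ\RR^{n+m}f\circ H_{n,m}^{-1}\quad\text{on }I,
\]
where $H_{n,m}(z)=H_n(az)/H_n(a)$ for a suitable real $a\neq0$.

The map $H_{n,m}$ fixes $0$ and $1$ and has the same dilatation as $H_n$. So $|H_{n,m}^{\pm1}-\id|\le C\lambda_0^n$ on $I$, \emph{independently of $m$}. By Proposition~\ref{prop:split}, the renormalizations of $f$ are uniformly Lipschitz. It follows that
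\[
\|\RR^{n+m}f-\RR^mP_n\|_{C^0(I)}\le C\lambda_0^n ,
\]
and the same holds for $\tilde f$. The maps $P_n$ and $\tilde P_n$ have the same combinatorics and moduli bounded below. By Theorem~\ref{thm:AL},
\[
\|\RR^{n+m}f-\RR^{n+m}\tilde f\|_{C^0(I)}\le C(\lambda_0^n+\lambda_1^m).
\]
Taking $m=n$ and $m=n+1$, we obtain
\[
\|\RR^nf-\RR^n\tilde f\|_{C^0(I)}\le C\lambda_2^n,\qquad\lambda_2=\max(\lambda_0,\lambda_1)^{1/2}.
\]

It remains to pass to the $C^r$ norm. By Proposition~\ref{prop:split}, $\|\RR^nf-G_n\|_{C^r(I)}\le C\lambda_0^n$, and likewise for $\tilde f$. So $\|G_n-\tilde G_n\|_{C^0(I)}\le C\lambda_2^n$. The differences $G_n-\tilde G_n$ are uniformly bounded on a complex neighbourhood of $I$, and hence bounded in $C^{2r}(I)$. The interpolation inequality
\[
\|u\|_{C^r}\le C\|u\|_{C^0}^{1/2}\|u\|_{C^{2r}}^{1/2}
\]
gives $\|G_n-\tilde G_n\|_{C^r(I)}\le C\lambda_2^{n/2}$. The theorem follows with $\lambda=\lambda_2^{1/2}$. \qed

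\end{document}
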